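\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Dual}{\textsc{Dual}}
\newcommand{\FG}{\mathsf{FG}}
\newcommand{\G}{\mathcal G}

\title{On Monotone Duality and Minimal Good-for-MDPs Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A good-for-MDPs (GFM) automaton can wait until the long-run behaviour of a model is known, and then guess it. For a conjunction of disjunctions of persistence properties $\FG\,v$, a smallest such automaton needs one guess for each minimal transversal of a hypergraph. Constructing it therefore amounts to monotone dualisation, whose decision version asks whether a monotone CNF and a monotone DNF are equivalent. To our knowledge, the $N^{O(\log N/\log\log N)}$ bound that Fredman and Khachiyan gave for this problem in 1996 has not been improved in general.

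We give a deterministic algorithm that decides monotone duality in time
\[N^{O\left(\sqrt{\log N/\log\log N}\right)}.\]
We also show that, under the Exponential Time Hypothesis, this is optimal up to the constant in the exponent. Under this hypothesis, duality is thus not decidable in polynomial time, and minimal transversals cannot be listed in output-polynomial time. Both bounds carry over to the construction of minimal GFM automata for these properties.
\end{abstract}

\section{Introduction}

Good-for-MDPs (GFM) automata \cite{HPSSTW20} are nondeterministic automata whose choices can be left to the strategy of a Markov decision process (MDP) without any loss in the probability of acceptance. They allow every $\omega$-regular objective to be analysed, or learned, with a B\"uchi condition. As their size enters the cost of every later step, one would like them to be small. Schewe, Tang, and Zhanabekova \cite{STZ} have shown that the GFM property is decidable, and that minimising GFM automata is {\sf PSPACE}-hard.

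This hardness is inherited from the universality problem for finite automata. Translations from temporal logic use nondeterminism in a more specific way: they guess which subformulas will hold from some point on \cite{SEJK16}. This leads us to ask what it costs to find a smallest sufficient set of guesses. The question already arises for the formulas
\[
\varphi_A=\bigwedge_{a\in A}\ \bigvee_{v\in a}\FG\,v ,
\]
where $A$ is a family of sets of atomic propositions. The guesses required here are the minimal transversals of $A$, that is, the minimal sets that meet every member of $A$.

Listing these sets is the \emph{monotone dualisation} problem. Its decision version, \Dual, asks whether a monotone CNF and a monotone DNF are equivalent. Many problems from database theory, learning, and artificial intelligence are equivalent to it \cite{EG95,BI95,EMG08}, and whether it can be solved in polynomial time is a long-standing question \cite{JYP88,EMG08}. Fredman and Khachiyan \cite{FK96} decide \Dual{} in time $N^{O(\log N/\log\log N)}$ on inputs of size $N$. Later work has given bounds on the nondeterminism \cite{EGM03,KS03}, parallel time \cite{Elb08}, and space \cite{Got13} required, and polynomial algorithms for special classes \cite{EG95,EGM03,Mary24}. We know of no better time bound for the general problem, and of no superpolynomial lower bound under a standard hypothesis.

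We show that, under the Exponential Time Hypothesis (ETH), the complexity of \Dual{} is
\[
N^{\Theta(t(N))},\qquad\text{where}\quad t(N)=\sqrt{\frac{\log N}{\log\log N}} .
\]
We begin with the lower bound (Theorem~\ref{thm:lower}), which follows from a subexponential reduction from 3-SAT. We then turn to our main result, a deterministic algorithm with running time $N^{O(t(N))}$ (Theorem~\ref{thm:upper}). This upper bound is unconditional, and its exponent is the square root of that of Fredman and Khachiyan. We close by transferring both bounds to minimal GFM automata (Theorem~\ref{thm:gfm}).

Several ingredients have precedents. The algorithm retains the step from \cite{FK96,EGM03} that guesses a clause in order to discard all terms that miss a rare variable. It exploits pairwise conflicts between clauses and terms in the manner of Yannakakis' protocol for clique versus independent set \cite{Yan91}, and it uses multiplicative weights as in prediction with specialists \cite{FSSW97}. The idea that is new here is that a few clauses can encode superpolylogarithmically many decisions of the search at once. The reduction uses Reed--Solomon codes. Its use of short hash values to force conflicts was inspired by constructions of unambiguous DNFs \cite{BBGJK23,Pab26}.

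\section{Preliminaries}

Logarithms are binary, except for $\ln$. ETH \cite{IP01} states that there is a $c>0$ such that no deterministic algorithm decides 3-SAT over $n$ variables in time $O(2^{cn})$.

\subsection{Monotone Duality}

Let $V$ be a finite set of \emph{variables} and let $A,B\subseteq 2^V$. We call the members of $A$ \emph{clauses} and the members of $B$ \emph{terms}. The problem \Dual{} asks whether
\[
\bigwedge_{a\in A}\bigvee_{v\in a}v
\qquad\text{and}\qquad
\bigvee_{b\in B}\bigwedge_{v\in b}v
\]
are equivalent. We write $N$ for the size of the input, so that $|V|,|A|,|B|\le N$, and put $L=\lceil\log N\rceil$. A set $X\subseteq V$ is a \emph{transversal} of $A$ if it meets every clause, and $\Tr(A)$ is the family of inclusion-minimal transversals.

The DNF implies the CNF if, and only if, every clause meets every term. We call such a pair $(A,B)$ \emph{intersecting}. This is easy to check, so we consider only intersecting pairs.

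A \emph{witness} is a transversal of $A$ that contains no term. The two formulas are equivalent if, and only if, there is no witness. As all terms are transversals, this is the case if, and only if, $\Tr(A)\subseteq B$. The roles of clauses and terms are symmetric: $X$ is a witness for $(A,B)$ if, and only if, $V\setminus X$ is a witness for $(B,A)$.

\begin{lem}\label{lem:conflict}
Let $X$ be a witness, $x\in X$, and $u\in V\setminus X$.
\begin{enumerate}
\item If $X\setminus\{x\}$ is not a witness, then there is a clause $a$ with $a\cap X=\{x\}$.
\item If $X\cup\{u\}$ is not a witness, then there is a term $b$ with $b\setminus X=\{u\}$.
\item For such a clause and such a term, $x\in b$ or $u\in a$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), $X\setminus\{x\}$ contains no term, so it misses a clause. In (2), $X\cup\{u\}$ is a transversal, so it contains a term. For (3), take an element of $a\cap b$. It is $x$ if it lies in $X$, and it is $u$ otherwise.
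\end{proof}

\subsection{Positions and Critical Variables}

A \emph{position} is a pair $(I,O)$ of disjoint subsets of $V$, the variables that have been put in and left out. The other variables are \emph{unassigned}. A set $X$ \emph{fits} the position if $I\subseteq X\subseteq V\setminus O$, and the position is \emph{viable} if some witness fits it. A clause is \emph{live} if it is disjoint from $I$, and a term is \emph{live} if it is disjoint from $O$. A position is \emph{final} if no clause is live or no term is live.

A variable $x\in I$ is \emph{critical} if there is no witness $X$ that fits $(I,O)$ and for which $X\setminus\{x\}$ is a witness, too. Symmetrically, $u\in O$ is critical if there is no witness $X$ that fits $(I,O)$ and for which $X\cup\{u\}$ is a witness. A critical variable stays critical when $I$ and $O$ grow.

\begin{lem}\label{lem:position}
Let $(I,O)$ be viable.
\begin{enumerate}
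\item If no clause is live, then $I$ is a witness. If no term is live, then $V\setminus O$ is a witness.
\item If all variables are assigned, then no clause and no term is live.
\item Let $v$ be unassigned. If one of $(I\cup\{v\},O)$ and $(I,O\cup\{v\})$ is not viable, then the other one is viable, and $v$ is critical in it.
\end{enumerate}
\end{lem}
\begin{proof}
Let $X$ be a witness that fits $(I,O)$. Then $I\subseteq X$ contains no term and $V\setminus O\supseteq X$ is a transversal, which gives (1). In (2), we have $I=X=V\setminus O$. For (3), $X$ fits one of the two positions. If $v$ were not critical there, then changing the value of $v$ in a suitable witness would give a witness that fits the other position.
\end{proof}

\subsection{Automata and MDPs}

We use nondeterministic B\"uchi automata (NBWs) with accepting states over the alphabet $2^V$. They may block. A rejecting sink, which we do not count as a state, makes them complete.

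Consider a finite MDP whose states are labelled with letters. The \emph{semantic} value of an NBW is the supremum, over all strategies, of the probability that the sequence of labels is in its language. For the \emph{syntactic} value, the strategy also selects the transitions of the NBW, depending only on the history, and has to produce an accepting run. The syntactic value is at most the semantic value. The NBW is \emph{GFM} if the two agree on all finite MDPs \cite{HPSSTW20,STZ}.

An \emph{end-component} is a strongly connected sub-MDP that is closed under the probabilistic transitions of its actions. Under every strategy, the states and actions that occur infinitely often almost surely form an end-component \cite{BK08}.

\section{ETH-Hardness}\label{sec:lower}

We reduce from 3-SAT. To avoid a clash of names, we refer to the variables of a 3-CNF as \emph{bits} and to its clauses as \emph{constraints}.

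We split the bits into blocks and introduce a variable for each assignment to a block. A set of variables can then cheat by offering two assignments to the same block. We arrange that every transversal that cheats contains a small transversal that cheats. There are few enough of those to list them all as terms, so that only honest transversals remain as witnesses.

\begin{defi}\label{def:reduction}
Let $\psi$ be a 3-CNF with $n\ge2$ bits and $M=O(n^3)$ distinct constraints. Let
\[
h=\lceil\log\max\{M,n\}\rceil,\qquad q=2^h,\qquad d=\lceil (n/h)^{1/3}\rceil .
\]
We add unused bits until there are $d^3h$ of them, and split them into $d^2$ blocks of $dh$ bits. Reading $dh$ bits as $d$ coefficients, we identify the assignments to a block with the polynomials of degree less than $d$ over $\mathbb F_q$. We fix pairwise different elements $\alpha_C\in\mathbb F_q$, one for each constraint $C$.
\begin{itemize}
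\item $V$ consists of the pairs $(j,p)$, where $1\le j\le d^2$ and $p$ is an assignment to block $j$. We say that $(j,p)$ \emph{satisfies} $C$ if this assignment makes a literal of $C$ true. A \emph{collision} is a set $\{(j,p),(j,p')\}$ with $p\ne p'$, and it \emph{separates} $C$ if $p(\alpha_C)\ne p'(\alpha_C)$.
\item $A$ has, for every constraint $C$ and every $y\in\mathbb F_q^{d^2}$, the clause
\[
a_{C,y}=\{(j,p)\in V\mid p(\alpha_C)\ne y_j\text{ or }(j,p)\text{ satisfies }C\}.
\]
\item $B$ consists of the transversals of $A$ that have at most $2d$ elements and contain a collision.
\end{itemize}
\end{defi}

The pair $(A,B)$ is intersecting because the terms are transversals.

\begin{lem}\label{lem:transversal}
A set $X\subseteq V$ is a transversal of $A$ if, and only if, every constraint is satisfied by a variable in $X$ or separated by a collision in $X$.
\end{lem}
\begin{proof}
$X$ misses $a_{C,y}$ if, and only if, no variable in $X$ satisfies $C$ and $p(\alpha_C)=y_j$ holds for all $(j,p)\in X$. A vector $y$ with the second property exists if, and only if, no collision in $X$ separates $C$.
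\end{proof}

\begin{lem}\label{lem:reduction}
$(A,B)$ has a witness if, and only if, $\psi$ is satisfiable.
\end{lem}
\begin{proof}
\textbf{`if':} A satisfying assignment defines a set $X$ with one variable for each block. It is a transversal by Lemma~\ref{lem:transversal}. It contains no collision, and hence no term.

\textbf{`only if':} Let $X$ be a witness, and assume that it contains a collision. Two different polynomials of degree less than $d$ agree on at most $d-1$ points, so this collision separates all but at most $d-1$ constraints. By Lemma~\ref{lem:transversal}, each remaining constraint is satisfied by one variable of $X$ or separated by two. Together with the collision, these variables form a transversal with at most $2+2(d-1)=2d$ elements. This is a term contained in $X$, a contradiction.

Thus $X$ holds at most one assignment for each block. By Lemma~\ref{lem:transversal}, these assignments together satisfy every constraint.
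\end{proof}

\begin{thm}\label{thm:lower}
Under ETH, there is an $\eta>0$ such that \Dual{} cannot be decided in time $O(N^{\eta\,t(N)})$. In particular, \Dual{} is then not in {\sf P}.
\end{thm}
\begin{proof}
We have $|V|=d^2q^d$ and $|A|\le q^{d^2+1}$. We obtain $B$ by inspecting the at most $(|V|+1)^{2d}=q^{O(d^2)}$ sets with at most $2d$ elements. As $h=\Theta(\log n)$, both the size of $(A,B)$ and the time needed to construct it are bounded by some
\[
N_0=2^{\Theta(hd^2)}=2^{\Theta(n^{2/3}\log^{1/3}n)} .
\]
The function $N^{t(N)}$ is increasing for large $N$, and
\[
t(N_0)\log N_0=\frac{(\log N_0)^{3/2}}{(\log\log N_0)^{1/2}}\le c'n
\]
for a constant $c'$. By Lemma~\ref{lem:reduction}, an algorithm with running time $O(N^{\eta\,t(N)})$ would decide 3-SAT in time $2^{\eta c'n+o(n)}$. This contradicts ETH when $\eta c'<c$.
\end{proof}

\section{Decision Procedure for Duality}\label{sec:upper}

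\subsection{Overview of the Decision Procedure}

We build a witness one variable at a time. The algorithm cannot test viability. Instead, it tries all sequences of hints up to a certain length and checks each result. Our task is to show that few hints suffice whenever a witness exists.

\paragraph{Rare variables.}
Suppose that $v$ occurs in at most a fraction $\theta$ of the live terms. We try to leave $v$ out. If this is impossible, a hint names a clause that meets a witness only in $v$. Leaving out the rest of this clause removes all terms that do not contain $v$. This can happen only about $L/\log(1/\theta)$ times, and each hint has $O(L)$ bits.

\paragraph{Frequent variables.}
We try to put every other variable in. This can fail about $L/\theta$ times. If each failure needs its own hint, $\theta$ has to be inverse polynomial in $L$, and we arrive at the exponent of \cite{FK96}.

We use a far smaller $\theta$ and describe all failures together. By Lemma~\ref{lem:conflict}, a variable $u$ that has to stay out comes with a term $b_u$, a critical variable $x\in I$ comes with a clause $a_x$, and $u\in a_x$ holds unless $x\in b_u$. If no live term contains much of the critical variables, then a few clauses $a_x$ cover all failures. The following notion captures this.

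\begin{defi}
A position $(I,O)$ is \emph{$\varepsilon$-spread for $(A,B)$} if there is a probability distribution $\mu$ on the critical variables in $I$ such that $\mu(b)=\sum_{x\in b}\mu(x)\le\varepsilon$ holds for every live term $b$.
\end{defi}

\paragraph{The two stages.}
The first stage of the algorithm reaches a position that is final or spread, possibly with the roles of $A$ and $B$ exchanged. It needs only $O(L^{5/4})$ bits of hints. The second stage completes a spread position as outlined above. Together they give our main result.

\begin{thm}\label{thm:upper}
\Dual{} can be decided deterministically in time $N^{O(t(N))}$ and polynomial space. If an intersecting pair has a witness, then the algorithm returns one.
\end{thm}

\subsection{Detailed Constructions}

We fix an order on $V$ and let
\[
\kappa=\lfloor(\log L)/8\rfloor,\qquad K=2^\kappa\le L^{1/8}.
\]
We assume that $N$ is large enough for $\kappa\ge3$, as smaller inputs do not affect the bound.

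\subsubsection{Reaching a Spread Position}

We define a nondeterministic procedure \textsc{Spread}. It maintains a position, initially $(\emptyset,\emptyset)$, a weight for each clause and each term, initially $1$, and two \emph{loads} $\Lambda_I$ and $\Lambda_O$, initially $0$. We write $W_A$ and $W_B$ for the total weight of the live clauses and of the live terms, respectively.

The procedure stops as soon as the position is final, all variables are assigned, or one of the loads is at least $KL$. Until then, it repeats the following step.

Let $v$ be the first unassigned variable. Let $f_A$ be the fraction of $W_A$ carried by the live clauses that contain $v$, define $f_B$ in the same way for the terms, and let $f=\min\{f_A,f_B\}$. The \emph{level} $i(v)$ of the step is the largest $i\in\{0,\dots,L\}$ with $f\le4^{-i}$.
\begin{enumerate}
\item If $i(v)<\kappa$, the step is \emph{balanced}. It adds $v$ either to $I$ or to $O$.
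\item If $i(v)\ge\kappa$ and $f_B\le f_A$, the \emph{default} is to add $v$ to $O$. The alternative, a \emph{deviation}, adds $v$ to $I$, multiplies the weight of every live term that contains $v$ by $2^{i(v)}$, and increases $\Lambda_I$ by $i(v)$.
\item If $i(v)\ge\kappa$ and $f_A<f_B$, the default is to add $v$ to $I$. A deviation adds $v$ to $O$, multiplies the weight of every live clause that contains $v$ by $2^{i(v)}$, and increases $\Lambda_O$ by $i(v)$.
\end{enumerate}

\begin{lem}\label{lem:weights}
In every run of \textsc{Spread}, both loads stay below $2KL$, both $W_A$ and $W_B$ stay below $2^{3L}$, and the values $f$ of all steps sum up to at most $5L$.
\end{lem}
\begin{proof}
A deviation increases a load by at least $1$ and at most $L$, and the run stops when a load reaches $KL$. Thus, the loads stay below $KL+L\le2KL$, and there are at most $KL$ deviations of each of the two kinds.

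$W_B$ can only grow in a deviation into $I$. If its level is $i$, then $f_B=f\le4^{-i}$, so $W_B$ grows by a factor of at most
\[
1+2^if\le1+2^{-i}\le1+1/K .
\]
Hence $W_B\le 2^L(1+1/K)^{KL}\le2^Le^L<2^{3L}$. The same holds for $W_A$.

Now consider $\Phi=\ln W_A+\ln W_B$. It is initially at most $2L$. It is nonnegative before every step, as there is then a live clause and a live term, and all weights are at least $1$. Adding $v$ to $I$ multiplies $W_A$ by $1-f_A\le e^{-f}$, and adding $v$ to $O$ multiplies $W_B$ by $1-f_B\le e^{-f}$. The at most $2KL$ deviations increase the respective other summand of $\Phi$ by at most $1/K$ each. The values $f$ of all steps but the last therefore sum up to at most $4L$, and the last step has $f\le1$.
\end{proof}

A deviation of high level has many possible places in a run, but it also uses up much of the load. The next lemma shows that these effects cancel.

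\begin{lem}\label{lem:runs}
\textsc{Spread} has $2^{O(L^{5/4})}$ runs. They can be enumerated with polynomial delay and in polynomial space.
\end{lem}
\begin{proof}
A step of level $i<L$ has $f>4^{-i-1}$. By Lemma~\ref{lem:weights}, a run has at most $20L\cdot4^i$ steps of level $i$. This also holds for $i=L$, because a run has at most $|V|\le2^L$ steps. A balanced step has $f>4^{-\kappa}=K^{-2}$, so a run has at most $5LK^2$ balanced steps.

A run is determined by one bit for each balanced step together with a list of its deviations. We record a deviation by its level $i$ and its index among the steps of level $i$. This takes $O(i+\log L)$ bits, which is $O(i)$ because $i\ge\kappa=\Omega(\log L)$. The levels of all deviations sum up to $\Lambda_I+\Lambda_O<4KL$. A run is thus described by $O(LK^2)=O(L^{5/4})$ bits.

The runs are the branches of a binary tree of depth at most $|V|$, and the weights are integers with $O(L)$ bits. A depth-first traversal enumerates them.
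\end{proof}

\begin{lem}\label{lem:spread}
If $(A,B)$ has a witness, then some run of \textsc{Spread} ends in a viable position $(I,O)$ such that
\begin{enumerate}
\item $(I,O)$ is final, or
\item $(I,O)$ is $3/K$-spread for $(A,B)$, or
\item $(O,I)$ is $3/K$-spread for $(B,A)$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a run that preserves viability in its balanced steps, and deviates only when the default would lead to a position that is not viable. By Lemma~\ref{lem:position}(3), all its positions are viable, and the variable of every deviation is critical.

Suppose that its last position is not final. By Lemma~\ref{lem:position}(2), it has then stopped because of a load. We treat the case $\Lambda_I\ge KL$; the case $\Lambda_O\ge KL$ is symmetric and gives (3).

Let $S$ be the set of variables that have been added to $I$ by deviations, and let $\mu(x)=i(x)/\Lambda_I$ for $x\in S$. This is a probability distribution on critical variables. A term $b$ that is live at the end has been live throughout, so its weight is
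\[
2^{\sum_{x\in b\cap S}i(x)}\le W_B<2^{3L}.
\]
Consequently, $\mu(b)\le3L/\Lambda_I\le3/K$.
\end{proof}

\subsubsection{Completing a Spread Position}

We now define a deterministic polynomial-time procedure \textsc{Complete}. It receives $(A,B)$, a position, an integer $\gamma$ with $1\le\gamma\le L$, and \emph{advice}. The advice consists of $r$ pairs $(v,a)\in V\times A$ for different variables $v$, and of $k$ further clauses, whose union we denote by $Z$.

While there are a live term and an unassigned variable, the procedure takes the first unassigned variable $v$. It calls $v$ \emph{rare} if $v$ occurs in at most a fraction $2^{-\gamma}$ of the live terms, and \emph{frequent} otherwise. No weights are used here.
\begin{enumerate}
\item If $v$ is rare and the advice contains a pair $(v,a)$, it adds $v$ to $I$ and $a\setminus\{v\}$ to $O$. It aborts if the two sets then overlap.
\item If $v$ is rare and the advice contains no such pair, it adds $v$ to $O$.
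\item If $v$ is frequent, it adds $v$ to $O$ if $v\in Z$, and to $I$ otherwise.
\end{enumerate}
At the end, it returns $V\setminus O$.

\begin{lem}\label{lem:complete}
Let $(I_0,O_0)$ be viable and $\varepsilon$-spread for $(A,B)$, where $0<\varepsilon<1$. Then there is advice with
\[
r\le\frac L\gamma+1\qquad\text{and}\qquad k\le\frac{\log(2^\gamma L+1)}{\log(1/\varepsilon)}+1
\]
for which \textsc{Complete}, started in $(I_0,O_0)$, returns a witness.
\end{lem}
\begin{proof}
We first describe an ideal execution, which has access to viability. We then show that short advice reproduces it. The ideal execution selects and classifies variables, and stops, in the same way as \textsc{Complete}.

\emph{Rare variables.} If $v$ is rare and $(I,O\cup\{v\})$ is viable, we move to that position. Otherwise, $(I\cup\{v\},O)$ is viable and $v$ is critical in it. Choose a witness $Y$ that fits this position and, by Lemma~\ref{lem:conflict}(1), a clause $a$ with $a\cap Y=\{v\}$. We record $(v,a)$ and move to
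\[
\bigl(I\cup\{v\},\,O\cup(a\setminus\{v\})\bigr),
\]
which is viable because $Y$ fits it. Every term meets $a$, so every term that is still live contains $v$. The number of live terms is therefore multiplied by at most $2^{-\gamma}$. It is at most $2^L$ initially and at least $1$ before each step. Hence we record at most $L/\gamma+1$ pairs.

\emph{Frequent variables.} If $v$ is frequent and $(I\cup\{v\},O)$ is viable, we move to that position. Otherwise, we add $v$ to $O$, where it is critical, and call $v$ a \emph{failure}. A failure multiplies the number of live terms by less than $1-2^{-\gamma}\le e^{-2^{-\gamma}}$. There are thus at most $\ell=2^\gamma L+1$ failures.

All positions of this execution are viable. By Lemma~\ref{lem:position}(1,2), the set $X=V\setminus O$ obtained at the end is a witness. It fits all positions of the execution, including $(I_0,O_0)$.

\emph{Covering the failures.} Let $\mu$ be a distribution that shows that $(I_0,O_0)$ is $\varepsilon$-spread. Every $x$ in its support is critical, so there is a clause $a_x$ with $a_x\cap X=\{x\}$. Every failure $u$ is critical, so there is a term $b_u$ with $b_u\setminus X=\{u\}$.

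The set $O_0$ is disjoint from $X$ and does not contain $u$. The term $b_u$ is therefore live in $(I_0,O_0)$, and $\mu(b_u)\le\varepsilon$. By Lemma~\ref{lem:conflict}(3), $u\notin a_x$ implies $x\in b_u$. For every failure $u$, we thus have
\[
\Pr_{x\sim\mu}[u\notin a_x]\le\varepsilon .
\]
Let $k=\lfloor\log\ell/\log(1/\varepsilon)\rfloor+1$, and draw $x_1,\dots,x_k$ independently from $\mu$. The probability that some failure lies outside of $Z=a_{x_1}\cup\dots\cup a_{x_k}$ is at most $\ell\varepsilon^k<1$. We fix a choice for which $Z$ contains all failures.

\emph{Reproducing the execution.} The advice consists of the recorded pairs and the clauses $a_{x_1},\dots,a_{x_k}$. We show by induction over the steps that \textsc{Complete} follows the ideal execution. For rare variables, this holds by the choice of the pairs. A failure is in $Z$, so it is added to $O$. A frequent variable that is not a failure lies in $X\setminus I_0$. As $Z\cap X\subseteq\{x_1,\dots,x_k\}\subseteq I_0$, it is not in $Z$, so it is added to $I$. Thus, \textsc{Complete} returns $X$.
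\end{proof}

\subsubsection{Complexity}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We first check that $(A,B)$ is intersecting. Let $\varepsilon=3/K$ and $\gamma=\lceil\sqrt{L\log L}\,\rceil$. As $\log(1/\varepsilon)=\kappa-\log3=\Omega(\log L)$, the bounds of Lemma~\ref{lem:complete} give
\[
r+k=O\Bigl(\frac L\gamma+\frac{\gamma}{\log L}\Bigr)=O\Bigl(\sqrt{\frac L{\log L}}\Bigr)=O(t(N)).
\]
For the last position $(I,O)$ of each run of \textsc{Spread}, we generate the following candidates:
\begin{itemize}
\item the sets $I$ and $V\setminus O$;
\item the outputs of \textsc{Complete} on $(A,B)$ and $(I,O)$, for all advice within these bounds; and
\item the complements of the outputs of \textsc{Complete} on $(B,A)$ and $(O,I)$, for all advice within these bounds.
\end{itemize}
We test each candidate for being a witness, and report that the formulas are equivalent if none is.

If there is a witness, then Lemma~\ref{lem:spread} provides a run with one of three outcomes. For the first, Lemma~\ref{lem:position}(1) shows that one of the candidates is a witness. For the other two, Lemma~\ref{lem:complete} does. The algorithm is therefore correct.

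There are $2^{O(L^{5/4})}=N^{O(L^{1/4})}$ runs by Lemma~\ref{lem:runs}, and $N^{O(r+k)}$ choices of advice. Each candidate takes polynomial time, and space can be reused. As $L^{1/4}=O(t(N))$, the total time is $N^{O(t(N))}$.
\end{proof}

The standard translation between deciding and listing \cite{BI95} preserves both of our bounds.

\begin{cor}\label{cor:listing}
Given $A$ and a number $m$, we can list $\min\{m,|\Tr(A)|\}$ minimal transversals in time $N^{O(t(N))}$, where $N$ is the size of $A$ plus the number of sets listed.

Under ETH, there is an $\eta>0$ such that $\Tr(A)$ cannot be computed in time $O(N^{\eta\,t(N)})$, where $N$ is the combined size of input and output.
\end{cor}
\begin{proof}
Let $B$ be the family of minimal transversals listed so far. Then $(A,B)$ is intersecting. If it has no witness, then $B=\Tr(A)$. Otherwise, we shrink a witness to a minimal transversal. It is new, as the witness contains no member of $B$. Theorem~\ref{thm:upper} bounds the time of each round.

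Conversely, if an intersecting pair $(A,B)$ has no witness, then $\Tr(A)\subseteq B$. We can thus decide \Dual{} by running a listing algorithm for the time it would need on an output as large as $B$, and checking that it has terminated with a subfamily of $B$. Theorem~\ref{thm:lower} now applies.
\end{proof}

\section{Minimal GFM Automata}\label{sec:gfm}

We return to the formulas $\varphi_A$ from the introduction. To exclude constant formulas, we assume $A\ne\emptyset$ and $\emptyset\notin A$. For a word $w$ over $2^V$, let $P(w)$ be the set of propositions that occur in all but finitely many of its letters. Then $w$ satisfies $\varphi_A$ if, and only if, $P(w)$ is a transversal of $A$.

\begin{defi}
For $B\subseteq2^V$, the NBW $\G_B$ has an initial state $q_0$ and an accepting state $q_b$ for each $b\in B$. From $q_0$, it can move to any state on any letter. From $q_b$, it stays in $q_b$ on the letters that contain $b$, and blocks on all others.
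\end{defi}

$\G_B$ accepts the words $w$ for which $P(w)$ contains a member of $B$. In particular, $\G_{\Tr(A)}$ recognises $\varphi_A$. We represent its transitions by conjunctions of propositions, so that its description is polynomial in $|V|+|B|$.

\begin{lem}\label{lem:isgfm}
$\G_B$ is GFM.
\end{lem}
\begin{proof}
In a finite MDP, call an end-component \emph{suitable} if some $b\in B$ is contained in the labels of all its states. Under every strategy, almost every path whose sequence of labels is accepted ends up in a suitable end-component. The semantic value is therefore at most the maximal probability of reaching one.

This probability is attained syntactically. We keep the automaton in $q_0$ and follow an optimal strategy for reaching a suitable end-component. On arrival, we move to the corresponding state $q_b$ and only use actions of this end-component from then on.
\end{proof}

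\begin{lem}\label{lem:minimal}
Every NBW for $\varphi_A$ has at least $|\Tr(A)|+1$ states.
\end{lem}
\begin{proof}
For $T\in\Tr(A)$, the word $T^\omega$ is accepted. There is thus a reachable accepting state $s_T$ on a cycle that reads only the letter $T$. If $s_T=s_{T'}$ for $T\ne T'$, alternating between the two cycles yields an accepted word $w$ with $P(w)=T\cap T'$. This is a proper subset of $T$, and hence not a transversal. The states $s_T$ are therefore pairwise different.

The words $\emptyset^jV^\omega$ are accepted for all $j$, so some reachable state $s$ lies on a cycle that reads only the letter $\emptyset$. If $s=s_T$, we obtain an accepted word $w$ with $P(w)=\emptyset$ in the same way. This is impossible, as $A\ne\emptyset$.
\end{proof}

$\G_{\Tr(A)}$ is thus a smallest GFM automaton for $\varphi_A$, and it is even a smallest NBW.

\begin{thm}\label{thm:gfm}
A smallest GFM automaton for $\varphi_A$ can be constructed in time $N^{O(t(N))}$, where $N$ is the length of $\varphi_A$ plus the number of states of this automaton.

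Given $\varphi_A$ and a bound $m$ in unary, of total size $N$, one can decide in time $N^{O(t(N))}$ whether $\varphi_A$ has a GFM automaton with at most $m$ states. Under ETH, this cannot be decided in time $N^{o(t(N))}$.
\end{thm}
\begin{proof}
By Lemmas~\ref{lem:isgfm} and~\ref{lem:minimal}, the answer to the decision problem is positive if, and only if, $|\Tr(A)|<m$. Both upper bounds follow from Corollary~\ref{cor:listing}.

For the lower bound, let $(A,B)$ be an intersecting pair. The cases $A=\emptyset$ and $\emptyset\in A$ are trivial. Otherwise, we compute $B_0=B\cap\Tr(A)$ in polynomial time by testing each term for minimality. There is no witness if, and only if, $|\Tr(A)|\le|B_0|$, that is, if $\varphi_A$ has a GFM automaton with at most $|B_0|+1$ states. The claim follows from Theorem~\ref{thm:lower}.
\end{proof}

\section{Discussion}

We have reduced the exponent in the time bound for monotone duality from $O(\log N/\log\log N)$ to $O(\sqrt{\log N/\log\log N})$, and we have shown that, under ETH, only a constant factor in this exponent remains to be gained. Bounds of the form $N^{\Theta(t(N))}$ are stable under polynomial changes of $N$. They therefore apply to every problem that is polynomially equivalent to \Dual{} \cite{EG95,BI95,EMG08}. Some hypothesis is needed for the lower bound, as \Dual{} is in {\sf coNP}.

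For GFM automata, this determines the cost of finding a smallest set of guesses for the formulas $\varphi_A$. Our results do not concern the complexity of recognising GFM automata, or of minimising them in general.

The analysis is asymptotic, and we have not tried to optimise its constants. It remains to be seen whether sharing clauses between many decisions of the search also speeds up dualisation in practice.

\end{document}
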